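# EFFICIENT ESTIMATION OF GROUP DIFFERENCES IN PROPORTIONAL HAZARDS REGRESSION WITH MOVING COVARIATES

Claude

*Autonomous unpublished manuscript*

Chen and Zhou [*Ann. Statist.* **35** (2007) 888–916] estimated the difference between two groups in a proportional hazards model with an unknown risk function $\psi$. Their covariate is fixed in time, and $\psi$ must be as smooth as the difference itself. We determine how much smoothness is really needed when a $d$-dimensional covariate may change with time and no smoothness is imposed on group assignment or censoring. If the covariate paths have dimension at least $D$, a constant log hazard ratio can be estimated efficiently when the Hölder exponent of $\psi$ exceeds $\max\{(d-D)/2,\,d/4\}$. Below this value it cannot be estimated at the root-$n$ rate. The floor $d/4$ is the price of an unspecified baseline hazard. If the baseline hazard is bounded above and below, the sharp threshold becomes $(d-D)/2$. Even then, no method that reads the covariates only at the failure times, as partial likelihood does, can pass below $d/4$. We also obtain the sharp thresholds for a difference that varies with the covariate.

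**1. Introduction.** A common task in survival analysis is to compare two groups after adjusting for a covariate whose effect has no known form. We use the counting process version [2] of Cox's model [6]. A subject is followed on $[0,1]$, with at-risk indicator $Y(t)$, group indicator $Z(t)\in\{0,1\}$ and covariate $X(t)\in[0,1)^d$. All three are predictable, and the last two are observed while $Y(t)=1$. The process $N(t)$ records the subject's failure, and

$$
(1.1)\qquad M(t)=N(t)-\int_0^t Y(u)\exp\{\psi(X(u))+Z(u)\rho(X(u))\}\,d\Lambda_0(u)
$$

is a martingale. The cumulative baseline hazard $\Lambda_0$ and the risk function $\psi$ are unknown. From $n$ i.i.d. subjects we wish to estimate the group difference $\rho$, which may be a constant $\theta$.

For a fixed covariate, Fan, Gijbels and King [8] estimated $\psi'$ by a local partial likelihood. Chen and Zhou [5] estimated relative risks and $\rho(x)$ directly, and Chen, Guo, Sun and Wang [4] developed a global version. The information bound for $\theta$ was calculated by Sasieni [18]. It was attained by Huang [11] with splines and by Zhong, Mueller and Wang [21] with neural networks. The usual argument for efficiency needs an estimator of $\psi$ that converges faster than $n^{-1/4}$. For a general Hölder function of exponent $s$, this means $s>d/2$.

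Time-varying covariates are usually regarded as a complication to which the same theory should extend; see Remark 4 of [5]. In this paper we show that they make the problem easier, and we find by how much. Suppose that a path spends time at most of order $\delta^D$ in any cube of side $\delta$. Thus $D=0$ for a fixed covariate and $D=1$ for a steadily increasing one, while Brownian motion allows every $D<\min(d,2)$. Put

$$
(1.2)\qquad d_*=\begin{cases}\max(d-D,\;d/2),&\text{if }\Lambda_0\text{ is unspecified},\\ d-D,&\text{if }d\Lambda_0/dt\text{ is bounded above and below}.\end{cases}
$$

We prove that $\theta$ can be estimated efficiently if $s>d_*/2$. If $\rho$ has Hölder exponent $\gamma$, it can be estimated at a point at the oracle rate $n^{-\gamma/(2\gamma+d)}$ if $s>d_*\gamma/(2\gamma+d)$. Neither threshold can be lowered.

A count explains (1.2). The $n$ paths visit most cubes of side $n^{-1/(d-D)}$. The risk sets at the failure times, however, contain only about $n^2$ covariate values, which cannot fill a grid finer than $n^{-2/d}$. The difficulty is that subjects from the two groups visit a small cube at different times, so the baseline hazard does not cancel when they are compared. We overcome this by weighting each risk set in turn. The weights keep the matrix of imbalances, indexed by time and location, small in operator norm, and this controls the bias for all baseline hazards at once.

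Several lines of earlier work are related. Robins et al. [16] and Kennedy et al. [12] found thresholds for treatment effects with fixed covariates and uncensored outcomes. There, smoothness of the propensity score compensates for roughness of the regression function. We assume no such smoothness, and our lower bounds build on their use of mixtures of local perturbations. Van der Vaart and van Zanten [20] and Deo [7] showed that occupation measures of diffusions are more regular than empirical measures; the exponent $d/2-1$ appears in [7] as a Donsker threshold. Balancing over a function class, combined with a pilot regression fit, is the method of Hirshberg and Wager [10], and was applied to discrete survival data in [14]. Our greedy rule is a matrix analogue of the load balancing rule of [3]. Recent work on inference for relative risks with neural networks includes [9].

Section 2 constructs the estimators and states their properties. Section 3 gives the lower bounds and Section 4 concludes. All proofs are in the Appendix.

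**2. Balanced risk set estimators.** Let $\|\cdot\|_{C^s}$ be the Hölder norm on the unit cube, with $s=1$ meaning Lipschitz. Fix $s>0$, $\gamma\in(0,\infty]$, $D\in[0,d]$ and $L>1$. The value $\gamma=\infty$ stands for $\rho\equiv\theta$ with $|\theta|\le L$. Our conditions are the following:

1. $\Lambda_0$ is continuous, normalized by $\Lambda_0(1)=1$, and $\|\psi\|_{C^s}\le L$, $\|\rho\|_{C^\gamma}\le L$;
2. for $z=0,1$ and $\Lambda_0$-almost every $t$, the measure $P\{Y(t)=1,Z(t)=z,X(t)\in dx\}$ has a density $f_z(t,x)$ with values in $[1/L,L]$;
3. there is a random variable $\Xi$ with $E\exp(\Xi/L)\le2$ such that, for all cubes $Q$,
$$
\mu(Q):=\int_0^1Y(t)I\{X(t)\in Q\}\,d\Lambda_0(t)\le\Xi\,\{\operatorname{side}(Q)\}^D.
$$

Let $\mathcal P$ be the class of laws satisfying conditions 1–3. It is invariant under continuous increasing changes of the time scale. Let $\mathcal P_b$ be the subclass in which $\Lambda_0$ has a density with values in $[1/L,L]$. The two lines of (1.2) refer to $\mathcal P$ and $\mathcal P_b$, respectively. The densities $f_z$ need not be continuous, and $X$ need not be Markov. The letters $C$ and $c$ denote positive constants that depend on neither $n$ nor the law.

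We first describe the weights. Fix a group $z$ and a cube $W\subset[0,1)^d$ of side $h$, with $n_h=nh^d\ge1$. Let $\mathcal R(t)$ be the set of subjects who, at time $t$, are at risk, in group $z$ and in $W$. Let $U_i(t)$ be the position of $X_i(t)$ when $W$ is rescaled to the unit cube. For weights $v\in[1/L,L]^{\mathcal R(t)}$, the *imbalance* of a function $g$ is

$$
(2.1)\qquad \Delta_t(g;v)=n_h^{-1}\sum_{i\in\mathcal R(t)}v_i\,g(U_i(t))-\int_{[0,1)^d} g(u)\,du .
$$

It has mean zero for the unknown weights $v_i^\circ(t)=1/f_z(t,X_i(t))$.

Let $V_\ell$ be the space of functions that are polynomials of degree at most $k$ on each dyadic cube of side $2^{-\ell}$. Let $\Pi_\ell$ be the $L^2$ projection onto $V_\ell$, and set

$$
e_\ell(g)=\|g-\Pi_\ell g\|_\infty,\qquad e_{-1}(g)=\|g\|_\infty .
$$

Let the vector $\phi_0$ list an orthonormal basis of $V_0$. For $\ell\ge1$, let $\phi_\ell$ list an orthonormal basis of $V_\ell\ominus V_{\ell-1}$ in which each function is supported on one dyadic cube of side $2^{1-\ell}$ [1]. By scaling, $|\phi_\ell|^2\le C2^{\ell d}$, and the $\Pi_\ell$ are uniformly bounded in the supremum norm. For integers $J\ge1$ and $R\ge n$, put $\delta_\ell=h2^{-\ell}$ and

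$$
(2.2)\qquad \sigma_\ell^2=\frac{1+2^{\ell d}(\delta_\ell^D+R^{-1})}{n_h},\qquad
u_t(v)=R^{-1/2}\Bigl(\frac{\Delta_t(\phi_\ell;v)}{\sigma_\ell}\Bigr)_{0\le\ell\le J}.
$$

Imbalances are recorded at the jumps of an *inspection process* $N^*$:

- For $\mathcal P$, we inspect at the failure times: $N^*=\sum_iN_i$ and $R=n$.
- For $\mathcal P_b$, we take $R=\max\{n,\lceil\delta_J^{-d}\rceil\}$, simulate $R$ independent standard exponential variables, and inspect at those that fall in $[0,1]$.

Let $\pi_t(v)\ge0$ be a predictable convex penalty and $p\ge2$ an integer. Starting from $S(0)=0$, define $v(t)$ as the minimizer, of least Euclidean norm, of

$$
(2.3)\qquad u_t(v)^TS(t-)^{p-1}u_t(v)+|u_t(v)|^{2p}+n^b\pi_t(v),
$$

where $dS(t)=u_t(v(t))\,u_t(v(t))^T\,dN^*(t)$. This is a convex program, and its solution is predictable. Write $\Delta_t(g)=\Delta_t(g;v(t))$ and

$$
\|\Delta(g)\|^2=E\int_0^1\Delta_t(g)^2\,d\Lambda_0(t).
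$$

PROPOSITION 1. *Suppose that $h^{-1}$, $2^J$, $R$ and $\pi_t$ are at most $n^a$ for a fixed $a$, and let $b=2ad+1$. Given $\eta>0$, take $p\ge(b+2a)/(2\eta)$. Then, uniformly over the class concerned and for every bounded $g$,*

$$
(2.4)\qquad \|\Delta(g)\|\le Cn^\eta\sum_{\ell=0}^J\sigma_\ell\,e_{\ell-1}(g)+Ce_J(g),
$$

$$
(2.5)\qquad E\int\pi_t(v(t))\,d\Lambda_0\le C\,E\int\pi_t(v^\circ(t))\,d\Lambda_0+o(1).
$$

In what follows, $p$ is a sufficiently large fixed integer, and an estimator is set to zero whenever its formula is undefined. For $\mathcal P$, the estimators depend only on the ordered failures and their risk sets.

2.1. *Estimation of a constant difference.* Let $\rho\equiv\theta$, suppose that $s>d_*/2$, and fix $s'\in(d_*/2,s)$. Write $r=e^\psi$. Let $m$ be a power of two in $[\log n,2\log n)$. The estimator has three steps.

First, set aside $\lfloor n/\log n\rfloor$ subjects as a pilot sample. Cut $[0,1]$ into $m$ intervals $T$ at the empirical quantiles of their failure times. On each dyadic cube of volume of order $n^{-1/4}$, let $\tilde r$ be the Nelson–Aalen estimate at time 1, computed from the pilot subjects while they are in that cube and in group 0. Put $\hat r=\Pi_{J_0}\tilde r$, where $k=\lceil s\rceil$ and $2^{-J_0s}\asymp n^{-\min(s,1)/(8d)}$. We continue to write $n$ for the number of remaining subjects.

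Second, compute the weights (2.3) in each group, with $h=1$, $2^J\asymp n^{1/(2s')}$ and

$$
\pi_t(v)=n^{-1}\sum_{i\in\mathcal R(t)}\{v_i-\tilde v_i(t)\}^2 .
$$

Here $Q$ denotes the dyadic cube of side $1/m$ containing $X_i(t)$, and $\tilde v_i(t)$ is $n|Q|/\#\{j\in\mathcal R(t):X_j(t)\in Q\}$ truncated to $[1/L,L]$. Rescale the weights within each such cube:

$$
w_i(t)=\kappa_Q(t)v_i(t),\qquad
\kappa_Q(t)=\min\Bigl\{2,\ \frac{\int_Q\hat r}{\int_Q\hat r+\Delta_t(I_Q\hat r)}\Bigr\}.
$$

Third, for each cell $\alpha=(T,Q,z)$, let $n_\alpha$ be the number of failures in the cell. Let $\hat\Lambda_\alpha$ be $n^{-1}$ times the sum of the weights $w_i(t)$ attached to these failures. It estimates

$$
\Lambda_\alpha=e^{\theta z}\,\Lambda_0(T)\int_Qr .
$$

Regress $\log\hat\Lambda_\alpha$ on $z$, an effect for $T$ and an effect for $Q$, by least squares with weights $n_\alpha$. The estimator $\hat\theta$ is the coefficient of $z$:

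$$
(2.6)\qquad \hat\theta=\frac{\sum_\alpha n_\alpha\hat z_\alpha\log\hat\Lambda_\alpha}{n\hat{\mathcal I}},\qquad \hat{\mathcal I}=n^{-1}\sum_\alpha n_\alpha\hat z_\alpha^2,
$$

where $\hat z_\alpha$ is the residual from the weighted regression of $z$ on the two sets of effects.

To state the limit, let $q$ be the measure $e^{\theta z}r(x)f_z(t,x)\,d\Lambda_0(t)\,dx$ on the triples $(t,x,z)$. Let $\tilde z$ be the residual of $z$ after projection, in $L^2(q)$, onto the closure of the additive functions $g_1(t)+g_2(x)$. Put $\mathcal I=\int\tilde z^2dq$. By conditions 1 and 2, $\mathcal I\ge c$. The score for $\theta$ is $\int Z\,dM$, and the scores for $(\Lambda_0,\psi)$ are $\int(g_1+g_2)\,dM$. Hence $\mathcal I^{-1}$ is the information bound, as in [11, 18].

THEOREM 1. *Let $\gamma=\infty$ and $s>d_*/2$, in either $\mathcal P$ or $\mathcal P_b$. Then $\sqrt n(\hat\theta-\theta)$ is bounded in probability, uniformly over the class. For every law in the class, $\hat{\mathcal I}\xrightarrow{p}\mathcal I$ and*

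$$
\sqrt n(\hat\theta-\theta)=\frac1{\mathcal I\sqrt n}\sum_{i=1}^n\int\tilde z(t,X_i(t),Z_i(t))\,dM_i(t)+o_p(1)\xrightarrow{d}N(0,\mathcal I^{-1}).
$$

REMARK 1. Condition 3 is easy to check when the baseline hazard is bounded. It holds with $D=1$ if some coordinate of $X$ increases at a rate bounded away from zero. Next, suppose that $X(t)$ has a bounded density, and that its conditional density given finitely many values at times up to $t-u$ is at most $Cu^{-Hd}$. This is true of Brownian motion with $H=1/2$, and of fractional Brownian motion of index $H$ [15], when they are started from a bounded density. Ordering the times gives

$$
E\mu(Q)^j\le j!\,\bigl(C\{\operatorname{side}(Q)\}^{D'}\bigr)^j\qquad\text{for every }D'<\min(d,1/H).
$$

A union bound over dyadic cubes then gives condition 3 for every $D<\min(d,1/H)$, with a suitable $L$. Follow-up spent outside the unit cube can be discarded. Table 1 shows the resulting sufficient conditions. For example, a Lipschitz risk function suffices for three Brownian covariates.

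TABLE 1
*Theorem 1 applies when $s$ exceeds the value shown*

| | $d=1$ | $d=2$ | $d=3$ | $d\ge4$ |
|---|---|---|---|---|
| Fixed covariate | 1/2 | 1 | 3/2 | $d/2$ |
| Every $D<\min(d,2)$, class $\mathcal P$ | 1/4 | 1/2 | 3/4 | $d/2-1$ |
| Every $D<\min(d,2)$, class $\mathcal P_b$ | 0 | 0 | 1/2 | $d/2-1$ |

2.2. *Estimating a difference that varies with the covariate.* Let $\gamma<\infty$ and fix a point $x_0$. The threshold $d_*\gamma/(2\gamma+d)$ is less than $\gamma$, so we may replace $s$ by $\min(s,\gamma)$. Take a cube $W\ni x_0$ of side $h=n^{-1/(2\gamma+d)}$, and let $u_0$ be the rescaled position of $x_0$. Compute the weights (2.3) in each group, with $k=3\lceil\gamma\rceil$, with the least $J\ge1$ such that $\delta_J\le h^{\gamma/s}$, and with

$$
\pi_t(v)=n_h|\Delta_t(\phi_0;v)|^2.
$$

Let $\xi(u)$ list the monomials of degree less than $\gamma$. Let $\hat A$ be $n_h^{-1}$ times the sum of $v_i\,\xi(U_i)\xi(U_i)^T$ over the failures in $W$ from group 0. Let $\hat B$ be $n_h^{-1}$ times the sum of $v_i\,\xi(U_i)$ over the failures in $W$ from group 1. Weights and positions are evaluated at the time of failure. Define

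$$
(2.7)\qquad \hat\rho(x_0)=\log\{\xi(u_0)^T\hat A^{-1}\hat B\}.
$$

THEOREM 2. *Let $s>d_*\gamma/(2\gamma+d)$, in either $\mathcal P$ or $\mathcal P_b$. Then, uniformly over the class,*

$$
\hat\rho(x_0)-\rho(x_0)=O_p\bigl(n^{-\gamma/(2\gamma+d)}\bigr).
$$

This is the usual optimal rate for the problem in which $\psi$ and $\Lambda_0$ are known.

REMARK 2. Take $d=1$ and $\gamma=2$, the local linear setting of [5], where both risk functions are assumed to have at least two derivatives. Theorem 2 gives the rate $n^{-2/5}$ if $s>2/5$ for a fixed covariate, and if $s>1/5$ when $D\ge1/2$. In $\mathcal P_b$ with $D=1$, every $s>0$ suffices.

**3. Lower bounds.** With $d/\gamma=0$ when $\gamma=\infty$, put

$$
a_1=\frac{2}{2+d/\gamma+(d-D)/s},\qquad a_2=\frac3{2+d/\gamma+d/s}.
$$

THEOREM 3. *Let $s<\gamma$, and let $L$ exceed a constant depending only on $d$. Then*

$$
\liminf_{n\to\infty}\ \inf_{\hat\rho}\ \sup_P\ P\{|\hat\rho-\rho(x_0)|\ge n^{-a}\}\ge\tfrac12
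$$

*in each of the following cases:*

(i) *$a>a_1$, $P$ ranges over $\mathcal P_b$, and $\hat\rho$ ranges over all estimators;*

(ii) *$a>a_2$, $P$ ranges over $\mathcal P$, and $\hat\rho$ ranges over all estimators;*

(iii) *$a>a_2$, $P$ ranges over $\mathcal P_b$, and $\hat\rho$ ranges over the estimators that use the covariate paths only through their values at the observed failure times.*

*These bounds hold with $Z$ fixed in time and no censoring before time 1. In* (i) *and* (iii), *they hold with $\Lambda_0(t)=t$ known.*

The oracle exponent is $1/(2+d/\gamma)$. It exceeds $a_1$ exactly when $s<(d-D)/(2+d/\gamma)$, and it exceeds $a_2$ exactly when $s<(d/2)/(2+d/\gamma)$. Since $\mathcal P_b\subset\mathcal P$, the thresholds in Theorems 1 and 2 are sharp for both classes. Below them, every estimator loses a power of $n$.

REMARK 3. Cox [6] discarded the intervals between failures on the ground that an arbitrary baseline hazard might vanish there. For $\mathcal P$ this costs nothing in the threshold: our estimators use only the risk sets, and by (i) and (ii) the full paths allow no improvement. For $\mathcal P_b$ it can cost a power of $n$. If $(d-D)/2<s<d/4$, then $\theta$ can be estimated efficiently, but by (iii) no local, spline, penalized or neural network partial likelihood estimator is uniformly root-$n$ consistent.

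REMARK 4. The gain from movement is due to proportionality of the hazards. Suppose that the hazard in group 0 could be a different Hölder function of $x$ at each time. Take $X(t)=X(0)+\Gamma(t)$ modulo 1, for any curve $\Gamma$, and let the hazard be a function of $x-\Gamma(t)$. This reproduces the problem with a fixed covariate. The construction for (i) with $D=0$ then shows that root-$n$ estimation of $\theta$ fails for $s<d/2$, however much $\Gamma$ moves.

**4. Conclusion.** We have found the smoothness thresholds for efficient and oracle-rate comparison of two groups in the proportional hazards model with time-varying covariates. Movement lowers the effective dimension from $d$ to $d-D$. An unspecified baseline hazard stops this reduction at $d/2$.

We have not settled the case of equality in the thresholds, or the exact rates below them. The lower bounds are minimax statements, and particular covariate dynamics may permit more. The estimators use $s$, $\gamma$, $D$ and $L$, and we have not studied their finite sample performance.

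## APPENDIX: PROOFS

For a matrix or operator, $\|\cdot\|_p$ denotes the Schatten norm, that is, the $\ell^p$ norm of the singular values. We regard a vector function $\nu(t)$ as the operator $\beta\mapsto\nu(\cdot)^T\beta$ with values in $L^2(\Lambda_0)$. Thus

$$
\|\nu\|_{2p}^{2p}=\operatorname{tr}\Bigl(\int\nu\nu^Td\Lambda_0\Bigr)^p.
$$

We use two known inequalities. The Schatten class of order $2p$ has type 2 [19]. By symmetrization and Kahane's inequality, independent random elements $\nu_j$ therefore satisfy

$$
(\mathrm{A}.1)\qquad \Bigl(E\Bigl\|\sum_j(\nu_j-E\nu_j)\Bigr\|_{2p}^{2p}\Bigr)^{1/p}\le C_p\sum_j\bigl(E\|\nu_j\|_{2p}^{2p}\bigr)^{1/p}.
$$

The same holds for the Euclidean norm. Rosenthal's inequality [17] states that, for independent $y_j\ge0$,

$$
E\Bigl(\sum y_j\Bigr)^p\le C_p\Bigl\{\Bigl(\sum Ey_j\Bigr)^p+\sum Ey_j^p\Bigr\}.
$$

Part (b) of the next lemma uses the Fourier argument behind the logarithmic bound for triangular truncation [13].

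LEMMA A.1. (a) *For a positive semidefinite matrix $S$ and a vector $u$,*

$$
\operatorname{tr}(S+uu^T)^p-\operatorname{tr}S^p\le2^p(u^TS^{p-1}u+|u|^{2p}).
$$

(b) *Let $A_0,\dots,A_K,G_0,\dots,G_K$ be positive semidefinite. Put $S_j=\sum_{l\le j}A_l$ and $G=\sum_jG_j$. Then*

$$
\sum_j\operatorname{tr}(G_jS_j^{p-1})\le\{C\log(K+2)\}^{p-1}\|G\|_p\|S_K\|_p^{p-1}.
$$

PROOF. (a) Assume $u\ne0$ and expand the power. Each of the $2^p-1$ remaining traces is a product of $j\ge1$ factors $u^TS^lu$, whose exponents $l$ sum to $p-j$. Define $y\ge0$ by $|u|^2y^{p-1}=u^TS^{p-1}u$. Jensen's inequality gives $u^TS^lu\le|u|^2y^l$. So each trace is at most $|u|^{2j}y^{p-j}\le\max(|u|^2y^{p-1},|u|^{2p})$.

(b) Let $\mathsf D(\omega)=\sum_{j=0}^Ke^{-2\pi ij\omega}$, so that $\int_0^1|\mathsf D|\le C\log(K+2)$. Put $A(\omega)=\sum_le^{-2\pi il\omega}A_l$ and $G(\omega)=\sum_je^{2\pi ij\omega}G_j$. Then $S_j=\int_0^1\mathsf D(\omega)e^{2\pi ij\omega}A(\omega)\,d\omega$. The sum to be bounded therefore equals

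$$
\int_{[0,1]^{p-1}}\operatorname{tr}\{G(\omega_1+\dots+\omega_{p-1})A(\omega_1)\cdots A(\omega_{p-1})\}\prod_l\mathsf D(\omega_l)\,d\omega_l .
$$

With $F=[A_0^{1/2},\dots,A_K^{1/2}]$, we have $A(\omega)=FUF^T$ for a unitary $U$. Hence $\|A(\omega)\|_p\le\|F\|_{2p}^2=\|S_K\|_p$. Likewise $\|G(\omega)\|_p\le\|G\|_p$. Hölder's inequality for Schatten norms completes the proof. □

PROOF OF PROPOSITION 1. *Step 1: the weights $v^\circ$.* Put $u_t^\circ=u_t(v^\circ(t))$ and $G=R\int u_t^\circ u_t^{\circ T}d\Lambda_0$. We claim that

$$
(\mathrm{A}.2)\qquad E\operatorname{tr}G^p\le Cn^{2ad}(\log n)^{2p},\qquad E\int|u_t^\circ|^{2p}d\Lambda_0\le C(\log n)^p .
$$

Split the subjects into at most $2n_h$ batches of size at most $\lceil h^{-d}\rceil$. Fix $\ell$ and a batch. Let $K(t)$ be the number of its members in $\mathcal R(t)$, and let $\nu(t)$ be the sum of $v_i^\circ\phi_\ell(U_i)$ over these members. Then $n_h\Delta_t(\phi_\ell;v^\circ)$ is the sum of $\nu(t)-E\nu(t)$ over the batches. By the Cauchy–Schwarz inequality,

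$$
\nu(t)\nu(t)^T\preceq L^2K(t)\sum_i\phi_\ell(U_i)\phi_\ell(U_i)^T,
$$

where the sum is over the same members.

The variable $K(t)$ is binomial with mean at most $2L$. Hence $P\{K(t)>\log n\}$ decays faster than any power of $n$. All quantities here are polynomially bounded, so we may replace the factor $K(t)$ by $\log n$ at a negligible cost. The integral of the right-hand side is then block diagonal. It has at most $2^{\ell d}$ blocks, indexed by cubes $Q\subset W$ of side at most $2\delta_\ell$. The block for $Q$ has trace at most $C2^{\ell d}(\log n)\sum_i\mu_i(Q)$, summed over the batch. Conditions 2 and 3 and Rosenthal's inequality give

$$
E\Bigl\{\sum_i\mu_i(Q)\Bigr\}^p\le C(2^{-\ell dp}+h^{-d}\delta_\ell^{Dp}).
$$

It follows that $E\|\nu\|_{2p}^{2p}\le Cn^{2ad}(n_h\sigma_\ell^2\log n)^p$. By (A.1),

$$
E\|\Delta_\cdot(\phi_\ell;v^\circ)\|_{2p}^{2p}\le Cn^{2ad}(\sigma_\ell^2\log n)^p .
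$$

For operators $F_\ell$ with a common target space, $\|[F_0,\dots,F_J]\|_{2p}^2=\|\sum F_\ell F_\ell^*\|_p\le\sum\|F_\ell\|_{2p}^2$. Since $J\le C\log n$, this gives the first part of (A.2).

For the second part, $|\nu(t)|^2\le C2^{\ell d}K(t)^2$. The Euclidean form of (A.1) gives

$$
E|\Delta_t(\phi_\ell;v^\circ)|^{2p}\le C(2^{\ell d}/n_h)^p\le C(R\sigma_\ell^2)^p,
$$

and we sum over $\ell$ by Minkowski's inequality.

*Step 2: the inspection process.* In both cases $N^*$ has at most $R$ jumps. Its intensity with respect to $\Lambda_0$ is at most $CR$. For $\Lambda_0$-almost every $t$, the intensity is at least $cR$ except with probability $Ce^{-cn}$, by a binomial tail bound. So, for predictable $H\ge0$,

$$
(\mathrm{A}.3)\qquad \frac cR\,E\int H\,dN^*\le E\int H\,d\Lambda_0\le\frac CR\,E\int H\,dN^*+Ce^{-cn}\sup H .
$$

*Step 3: comparison.* Write $S=S(1)$, and let $\Psi_t(v)$ be the sum of the first two terms of (2.3). Lemma A.1(a) and the minimizing property of $v(t)$ give

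$$
2^{-p}\operatorname{tr}S^p+n^b\int\pi_t(v)\,dN^*\le\int\Psi_t(v^\circ)\,dN^*+n^b\int\pi_t(v^\circ)\,dN^* .
$$

The process $\Psi_t(v^\circ)$ is predictable, so (A.3) applies to it. Split the integral defining $G$ at the inspection times and use Lemma A.1(b). Together with Young's inequality and (A.2), this gives

$$
\begin{aligned}
E\int\Psi_t(v^\circ)\,dN^*&\le C(\log n)^{p-1}E\bigl(\|G\|_p\|S\|_p^{p-1}\bigr)+CR(\log n)^p\\
&\le2^{-p-1}E\operatorname{tr}S^p+o(n^b).
\end{aligned}
$$

Consequently,

$$
2^{-p-1}E\operatorname{tr}S^p+n^bE\int\pi_t(v)\,dN^*\le n^bE\int\pi_t(v^\circ)\,dN^*+o(n^b).
$$

With (A.3), this proves (2.5). It also gives $E\operatorname{tr}S^p\le Cn^{b+2a}$. Hence the largest eigenvalue of $S$ has expectation at most $Cn^{2\eta}$.

Now apply (A.3) with $H=R\{\beta^Tu_t(v(t))\}^2$, for a fixed unit vector $\beta$ supported on level $\ell$. By homogeneity, $\|\Delta(\beta^T\phi_\ell)\|\le Cn^\eta\sigma_\ell|\beta|$ for every $\beta$. The coefficient vector of $g$ at level $\ell$ has length at most $e_{\ell-1}(g)$. Finally,

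$$
|\Delta_t(g-\Pi_Jg)|\le e_J(g)\{1+L\,\#\mathcal R(t)/n_h\},
$$

and the last factor has a bounded second moment. This proves (2.4). □

PROOF OF THEOREM 1. We write $\tilde O$ and $\tilde O_p$ for bounds that hold uniformly over the class, up to a power of $\log n$. There are $\tilde O(1)$ cells.

*Step 1: the pilot sample.* Let $n_0$ be its size, and let $Q'$ be one of the cubes used for $\tilde r$. The number at risk in $Q'$ is binomial with mean of order $n_0|Q'|$. So the martingale part of the Nelson–Aalen estimate has variance at most $C/(n_0|Q'|)$. Its compensator differs from $r(x)$, for $x\in Q'$, by at most $C|Q'|^{\min(s,1)/d}$ plus a term with exponentially small mean. Summing the variances over the cubes gives

$$
\|\tilde r-r\|_\infty=\tilde O_p\bigl(n^{-\min(s,1)/(4d)}\bigr).
$$

Moreover, the law of the observed failure times has a density with respect to $\Lambda_0$ that is bounded above and below. Thus, with probability tending uniformly to one,

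$$
(\mathrm{A}.4)\qquad \|\hat r-r\|_\infty\le C2^{-J_0s},\qquad c/m\le\Lambda_0(T)\le C/m\quad\text{for all }T.
$$

We condition on an arbitrary sequence of pilot samples satisfying (A.4).

*Step 2: the bias.* We first check that $\sigma_\ell\le Cn^{-1/2}2^{\ell s'}$ for $\ell\le J$. In both classes $d-D<2s'$. In $\mathcal P_b$ we have $2^{\ell d}/R\le1$. In $\mathcal P$ we have $s'>d/4$, so that

$$
2^{\ell d}/n\le C2^{\ell(d-2s')}\le C2^{2\ell s'}.
$$

Let $Q$ be a dyadic cube of side $1/m$. Since $I_Q\hat r\in V_{J_0}$ for large $n$, (A.4) and Taylor's theorem give $e_\ell(I_Q(r-\hat r))\le C2^{-s\max(\ell,J_0)}$. Also $e_\ell(I_Qr)\le Cm^s2^{-\ell s}$. By (2.4),

$$
\|\Delta(I_Q(r-\hat r))\|\le Cn^{\eta-1/2}2^{-J_0(s-s')}+Cn^{-s/(2s')},\qquad
\|\Delta(I_Q\hat r)\|=\tilde O(n^{\eta-1/2}).
$$

The compensator of $\hat\Lambda_\alpha$ is $\Lambda_\alpha+e^{\theta z}\int_T\epsilon_Q(t)\,d\Lambda_0$, where

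$$
\epsilon_Q(t)=\kappa_Q(t)\Bigl\{\int_Qr+\Delta_t(I_Qr)\Bigr\}-\int_Qr .
$$

When $\kappa_Q$ is not truncated,

$$
\epsilon_Q(t)=\kappa_Q(t)\Bigl\{\Delta_t(I_Q(r-\hat r))+\frac{\int_Q(\hat r-r)}{\int_Q\hat r}\,\Delta_t(I_Q\hat r)\Bigr\}.
$$

When it is truncated, $|\epsilon_Q(t)|\le C|Q|$ and $|\Delta_t(I_Q\hat r)|\ge c|Q|$. Therefore

$$
E\int|\epsilon_Q|\,d\Lambda_0\le C\bigl\{\|\Delta(I_Q(r-\hat r))\|+2^{-J_0s}\|\Delta(I_Q\hat r)\|+m^d\|\Delta(I_Q\hat r)\|^2\bigr\}.
$$

Since $2^{J_0}$ is a fixed positive power of $n$, this is $O(n^{-1/2-c})$ when $\eta$ is small enough. Hence

$$
(\mathrm{A}.5)\qquad \hat\Lambda_\alpha-\Lambda_\alpha=n^{-1}\sum_i\int I\{(t,X_i,Z_i)\in\alpha\}\,w_i\,dM_i+O_p(n^{-1/2-c}).
$$

*Step 3: linearization.* Let $q_\alpha=q(\alpha)$. Both $q_\alpha$ and $\Lambda_\alpha$ are of order $m^{-d-1}$. Since $w_i\le2L$, (A.5) gives $\hat\Lambda_\alpha/\Lambda_\alpha=1+\tilde O_p(n^{-1/2})$ simultaneously for all cells. The same is true of $n_\alpha/(nq_\alpha)$.

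Let $\tilde z_n$ be the residual of $z$ after projection, in $L^2(q)$, onto the additive functions that are constant on cells. Put $\mathcal I_n=\int\tilde z_n^2dq\ge\mathcal I\ge c$. By the normal equations, changing the weights by factors $1+O(\varepsilon)$ changes the residual by $O(\varepsilon)$ in $L^2(q)$. So $\hat z-\tilde z_n$ and $\hat{\mathcal I}-\mathcal I_n$ are $\tilde O_p(n^{-1/2})$.

The regression fits $\log\Lambda_\alpha$ exactly. Expanding the logarithm in (2.6) and using (A.5), we obtain

$$
(\mathrm{A}.6)\qquad \hat\theta-\theta=n^{-1}\sum_i\int F_n(t,X_i,Z_i)\,w_i\,dM_i+\tilde O_p(n^{-1/2-c}),
$$

where $F_n=(q_\alpha/\Lambda_\alpha)\tilde z_n/\mathcal I_n$ on the cell $\alpha$. The ratio $q_\alpha/\Lambda_\alpha$ is a weighted average of $f_z$ over the cell, so it is at most $L$. The martingale in (A.6) thus has variance at most $C/n$. This proves the uniform assertion.

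*Step 4: efficiency.* Now fix the law. By (A.4), the cells shrink in the coordinates $(\Lambda_0(t),x)$. Functions that are uniformly continuous in these coordinates are dense in $L^2(q)$, and such additive functions are dense in the additive subspace. Hence $\tilde z_n\to\tilde z$ in $L^2(q)$, $\mathcal I_n\to\mathcal I$, and the cell averages of $f_z$ converge boundedly in measure to $f_z$. It follows that $\hat{\mathcal I}\xrightarrow{p}\mathcal I$ and that $F_n\to F:=f_z\tilde z/\mathcal I$ in $L^2(q)$.

The histogram that defines $\tilde v_i$ has variance $O(m^d/n)$, and its mean converges to $f_z$ in $L^2(q)$. So $E\int\pi_t(v^\circ)\,d\Lambda_0\to0$, and by (2.5) the same holds for $v$. Also $|\kappa_Q(t)-1|\le Cm^d|\Delta_t(I_Q\hat r)|$. Together these facts give

$$
E\int n^{-1}\sum_iY_i(w_i-v_i^\circ)^2\,d\Lambda_0\to0 .
$$

Write

$$
F_nw_i-\tilde z/\mathcal I=(F_n-F)w_i+F(w_i-v_i^\circ).
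$$

The weights are bounded. So the first term tends to zero in mean square, and the second does too, as is seen by truncating $F$. By the martingale isometry, we may replace $F_nw_i$ by $\tilde z/\mathcal I$ in (A.6) with an error $o_p(n^{-1/2})$. Adding the pilot subjects to the sum causes an error of the same order. The central limit theorem completes the proof. □

PROOF OF THEOREM 2. Recall that $s\le\gamma$, $n_h^{-1/2}=h^\gamma$ and $\delta_J\asymp h^{\gamma/s}$. In $\mathcal P$, the assumption on $s$ gives $\gamma d/(2s)<2\gamma+d$, so that $R^{-1}=h^{2\gamma+d}\le C\delta_J^{d/2}$. In $\mathcal P_b$ we have $R^{-1}\le\delta_J^d$. In both cases,

$$
\sigma_\ell\le Ch^\gamma\bigl(1+h^{d/2}\delta_\ell^{-d_*/2}\bigr),\qquad \ell\le J.
$$

Let $r_z=e^{\psi+z\rho}$, regarded as a function on the rescaled window. Let $g$ be $r_z$ times an entry of $\xi\xi^T$. Taylor expansion of $r_z$ and the choice of $k$ give $e_\ell(g)\le C\delta_\ell^s$ for all $\ell\ge0$. Applying (2.4) to $g-\Pi_0g$, we obtain

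$$
\|\Delta(g-\Pi_0g)\|\le Ch^\gamma n^\eta\sum_{\ell=0}^J\bigl(\delta_\ell^s+h^{d/2}\delta_\ell^{s-d_*/2}\bigr)+Ch^\gamma .
$$

A power of $\delta_\ell$ is largest at $\ell=0$ or $\ell=J$. So each summand is at most

$$
C\bigl(h^s+h^{\gamma+d/2-\gamma d_*/(2s)}\bigr).
$$

Both exponents are positive. For $\eta$ small enough, the whole bound is therefore $O(h^\gamma)$.

A variance calculation gives $E\int\pi_t(v^\circ)\,d\Lambda_0\le C$. By (2.5), $\|\Delta(\Pi_0g)\|\le Ch^\gamma$ as well. The martingale parts of $\hat A$ and $\hat B$ have variance $O(n_h^{-1})$. Hence

$$
\hat A=\int\xi\xi^Tr_0\,du+O_p(h^\gamma),\qquad \hat B=\int\xi\,e^\rho r_0\,du+O_p(h^\gamma).
$$

The first integral has eigenvalues bounded above and below. By Taylor expansion at $x_0$, there is a bounded vector $\beta$ such that $e^\rho=\xi^T\beta+O(h^\gamma)$ on $W$ and $\xi(u_0)^T\beta=e^{\rho(x_0)}$. Thus $\hat A^{-1}\hat B=\beta+O_p(h^\gamma)$, and the result follows. □

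PROOF OF THEOREM 3. Put $\varepsilon=n^{-a}$. We construct two priors, under which $\rho(x_0)=-2\varepsilon$ and $\rho(x_0)=2\varepsilon$, such that the total variation distance between the laws of the data tends to zero. The theorem then follows from the usual testing inequality.

Define $\delta$ by $\delta^s=\varepsilon\log^4n$. If $\gamma<\infty$, define $h$ by $h^\gamma=\varepsilon\log n$. Let $\chi$ be a fixed smooth bump rescaled to width $h$, with $0\le\chi\le1$ and $\chi(x_0)=1$. If $\gamma=\infty$, let $h=1$ and $\chi\equiv1$. Since $s<\gamma$, we have $\delta\le h$ for large $n$. Covariate values are added modulo 1.

*Step 1: a curve.* Define a function $\Gamma_D$ of period 1 as follows. For $\ell=1,2,\dots$, the $\ell$th binary digits of the $d$ coordinates of $\Gamma_D(t)$ are the next $\lfloor\ell D\rfloor-\lfloor(\ell-1)D\rfloor$ unused binary digits of $t$, padded with zeros. For every $y\le1$, the range of $\Gamma_D$ is covered by $Cy^{-D}$ cubes of side $y$, and $\Gamma_D$ spends time at most $Cy^D$ per period in any such cube. The occupation measure of $\Gamma_d$ is uniform.

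In case (i), put $\Gamma=\Gamma_D$ and $D_0=D$. In cases (ii) and (iii), put $\Gamma=\delta\Gamma_d$ and $D_0=0$. By mollification, choose a smooth periodic function $B$ with values in $[0,1]$ that equals 1 on $\operatorname{range}(\Gamma)+[0,\delta]^d$ and vanishes outside the $\delta$-neighborhood of that set. Its derivatives of order $j$ are $O(\delta^{-j})$. Its support is covered by $C\delta^{-D_0}$ cubes of side $\delta$.

*Step 2: the priors.* Let $H=\lceil\delta^{D_0-d}\log^2n\rceil$. For each label $j\le H$, take two uniform *sites* $x_{j,1}$, $x_{j,-1}$ and a height $\tau_j$. The heights have density $\{\varphi(\tau-1)+\varphi(\tau+1)\}/2$, where $\varphi(\tau)=e^{-|\tau|/2}/4$. All these variables are independent. The two priors set

$$
(\mathrm{A}.7)\qquad \psi(x)+z\rho(x)=\pm\,\varepsilon\chi(x)\Bigl\{\sum_{j\le H}\sum_{\iota=\pm1}\iota\,\tau_jB(x-x_{j,\iota})-(2z-1)\Bigr\}.
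$$

Thus $\rho=\mp2\varepsilon\chi$.

A subject's group $z$ is decided by a fair coin. A *draw* for this subject consists of a uniform label $j$, independent uniform variables $U\in[0,\delta)^d$ and $V\in[0,1)$, and a sign $\zeta$ with

$$
P(\zeta=1\mid j,\tau)=\frac{\varphi(\tau_j-1)}{\varphi(\tau_j-1)+\varphi(\tau_j+1)}\in\Bigl[\frac14,\frac34\Bigr].
$$

The draw determines the path

$$
t\mapsto x_{j,\iota}+U+\Gamma(t+V),\qquad \iota=(2z-1)\zeta .
$$

In case (i), $\Lambda_0(t)=t$, and each subject follows the path of a single draw.

In cases (ii) and (iii), divide $[0,1]$ into $A=\lceil\delta^{-2d}\rceil$ equal blocks, and each block into $K$ equal slots. The prior selects one *active* slot uniformly and independently in each block. The function $\Lambda_0$ rises linearly by $1/A$ on each active slot and is constant elsewhere. In every slot, each subject receives a new independent draw and runs through one period of its path. In the inactive slots, $\zeta$ is replaced by a fair sign. We take $K=1$ in case (iii), so that $\Lambda_0(t)=t$, and $K=4^nA^2n$ in case (ii).

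*Step 3: the priors lie in the class.* With prior probability tending to one, the following three statements hold:

(a) $\max_j|\tau_j|\le C\log n$;

(b) each point lies in at most $C\log^2n$ of the supports of the functions $B(\cdot-x_{j,\iota})$;

(c) for each $\iota$, the density of $x_{j,\iota}+U+\Gamma(V)$, with $j$ uniform, lies in $[c,C]$.

Statement (a) is a union bound. For the other two, cover the unit cube by a grid of mesh between $\delta/4$ and $\delta/2$. The number of supports that meet a given grid cell is binomial with mean at most $C\log^2n$. Chernoff's bound and a union bound over the cells give (b).

The density in (c) is $H^{-1}\delta^{-d}\sum_j\nu(x-x_{j,\iota}-[0,\delta)^d)$, where $\nu$ is the occupation measure of $\Gamma$. As $x$ ranges over a grid cell, $x-[0,\delta)^d$ contains a fixed cube of side $\delta/3$ and lies in a fixed cube of side $2\delta$. For either cube $Q$, the variables $\nu(Q-x_{j,\iota})$ are independent, bounded by $C\delta^{D_0}$, and have mean $|Q|$. By Chernoff's bound, their sum is within a factor 2 of its mean, except with probability $2e^{-c\log^2n}$. A union bound gives (c).

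Under (a) and (b),

$$
\|\psi\|_{C^s}\le C\varepsilon\delta^{-s}\log^3n\to0,
$$

and $\|\rho\|_{C^\gamma}\to0$ by the choice of $h$. This gives condition 1, and it shows that the hazard relative to $\Lambda_0$ is at most 2. Given its path, a subject therefore survives with probability at least $e^{-2}$. With (c), this gives condition 2.

In case (i), condition 3 holds with a constant $\Xi$. In the other cases, $\mu$ is dominated by the average of $A$ uniform laws on cubes of side $\delta$, which are independent given $z$. By (c), each of these cubes meets a given grid cell with probability at most $C\delta^d$. Since $A\delta^d\ge\delta^{-d}$, Chernoff's bound shows that the supremum $\Xi$ of the density of $\mu$ satisfies

$$
P(\Xi>Cy)\le C\delta^{-d}\exp(-y\delta^{-d})\qquad\text{for }y\ge C.
$$

So condition 3 holds with exponent $d$, and hence with exponent $D$. Conditioning the priors on (a)–(c) changes the laws of the data by $o(1)$. We may therefore work with the unconditioned priors.

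*Step 4: reduction of the data.* Generate the failures by thinning. Each subject has an independent Poisson process of *candidate* times with mean measure $2\,d\Lambda_0$. A candidate is accepted with probability $\min\{1,\frac12e^{\psi+z\rho}\}$, evaluated at the subject's current covariate. The subject fails at the first accepted candidate.

In case (i), call all $n$ draws *revealed*. In the other cases, call a draw revealed if its slot contains a candidate of some subject. Let $\mathcal D$ consist of the sites, the groups, the candidate times and the revealed draws. The joint law of $(\mathcal D,\tau)$ is the same under both priors. In cases (i) and (iii), the data available to the estimator are a function of $\mathcal D$ and the acceptance indicators.

In case (ii) the estimator also sees the other slots. Given the sites and groups, the draws in inactive slots have a known law, free of $\tau$ and of the sign in (A.7). Consider a block that contains no candidate, and condition on $\tau$. Relative to the law in which all its slots are inactive, its draws have density $K^{-1}\sum_{l\le K}L_l$. Under that law the $L_l$ are independent, have mean 1 and are at most $2^n$. So the total variation distance between the two laws is at most $2^nK^{-1/2}$. The sum over all blocks is at most $A2^nK^{-1/2}=n^{-1/2}$.

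In all three cases it therefore suffices to compare the two joint laws of $\mathcal D$ and the acceptance indicators.

*Step 5: reflection.* Given $\mathcal D$, the heights are independent. If label $j$ occurs in no revealed draw, $\tau_j$ is symmetric about zero, and we put $\tau_j'=-\tau_j$. If it occurs in exactly one, with sign $\zeta$, then $\tau_j$ has density $\varphi(\cdot-\zeta)$, and we put $\tau_j'=2\zeta-\tau_j$. Otherwise we put $\tau_j'=\tau_j$. Then $(\mathcal D,\tau')$ has the same law as $(\mathcal D,\tau)$. So we may use $\tau$ with the plus sign in (A.7) and $\tau'$ with the minus sign.

Consider a candidate whose subject is in group $z$ and at the point $x$. The two log hazards differ by

$$
(\mathrm{A}.8)\qquad \varepsilon\chi(x)\Bigl\{\sum_{j,\iota}\iota\,(\tau_j+\tau_j')B(x-x_{j,\iota})-2(2z-1)\Bigr\}.
$$

Labels that occur in no revealed draw contribute nothing to the sum. At the subject's own site, $B(x-x_{j,\iota})=1$. If the subject's label occurs only once, this site contributes $2\iota\zeta=2(2z-1)$, which cancels the last term. Thus (A.8) vanishes unless one of two events occurs:

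- the subject's label occurs in another revealed draw;
- $x$ lies in the support attached to another site whose label is revealed.

Let $n_1$ be the number of candidates and $n_2$ the number of revealed draws. The sites are independent and uniform, so $x$ is uniform and independent of the labels and of the other sites. Given the candidate times, the expectation of $\chi(x)^2$ on the union of the two events is therefore at most

$$
Ch^dn_2(H^{-1}+\delta^{d-D_0})\le Ch^dn_2\,\delta^{d-D_0}.
$$

Suppose that (b) holds and that (a) holds for both $\tau$ and $\tau'$. This event has probability tending to one. On it, both log hazards are $o(1)$, and (A.8) is at most $C\varepsilon\chi(x)\log^3n$ in absolute value. Given $(\mathcal D,\tau)$, the acceptance indicators are independent. The Kullback–Leibler divergence between their two laws is at most $C$ times the sum of the squares of (A.8) over the candidates. Its expectation on this event is at most

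$$
(\mathrm{A}.9)\qquad C(\log n)^6\,\varepsilon^2h^d\delta^{d-D_0}\,E(n_1n_2).
$$

The variable $n_1$ is Poisson with mean $2n$. In case (i), $n_2=n$, so (A.9) is $\tilde O(n^2\varepsilon^{2+d/\gamma+(d-D)/s})$. This tends to zero for $a>a_1$. In cases (ii) and (iii), $n_2\le nn_1$, so (A.9) is $\tilde O(n^3\varepsilon^{2+d/\gamma+d/s})$. This tends to zero for $a>a_2$. By Pinsker's inequality and convexity, the total variation distance tends to zero. □
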